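\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{exes}{Examples}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Lattices at infinity and retractions onto Euclidean Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the prefix order of any Euclidean Artin group extends to a lattice with a cofinal action of $\Z$, hence to a Helly graph, and that the Artin group is a retract of a group acting on this lattice with finitely many orbits. In particular, every pure Euclidean Artin group is a retract of a weak Garside group of infinite type.

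The construction uses the standard generators, is the same in all types, and does not need reflections. For any affine arrangement which is simplicial at infinity, we show that the complexified complement is a homotopy retract of the classifying space of a Garside groupoid. This is an affine version of Deligne's theorem. It gives a proof of the $K(\pi,1)$ conjecture by lattices in all Euclidean types.
\end{abstract}

\section*{Introduction}

Most of what is known about Artin groups of spherical type comes from one fact: their prefix order is a lattice, and the Garside element $\Delta$ acts cofinally on it. This is the basis of Deligne's theorem that finite simplicial arrangements are $K(\pi,1)$ (see~\cite{deligne}). Haettel showed in~\cite{haettel} that a lattice with such an action is the vertex set of a Helly graph. He used lattices to build injective metrics in the Euclidean types $\tilde A_n$ and $\tilde C_n$, and obtained a metric proof of the $K(\pi,1)$ conjecture in these two families.

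In Euclidean type, the standard generators have no common multiple, so the prefix order is not a lattice. The usual remedy is to change generators. McCammond and Sulway embedded each Euclidean Artin group in a Garside group of infinite type, starting from the dual presentation (see~\cite{ms}). Their argument depends on a Coxeter element and on a type by type study of its horizontal root system. In this article we keep the standard generators, and we add the missing multiples at infinity. The larger group obtained in this way retracts onto the Artin group.

\begin{mthm}[Theorem~\ref{thm:artin}]\label{mthm:artin}
Let $A$ be an Artin group of Euclidean type, with positive monoid $A^+$. There exist a group $\Gamma$ containing $A$, a retraction $\Gamma\to A$, and a lattice $L$ on which $\Gamma$ acts, with the following properties.
\begin{itemize}
\item The action commutes with an increasing cofinal action of $\Z$, and $L$ is the vertex set of a $\Gamma$-invariant Helly graph.
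\item The action has finitely many orbits, and its stabilizers are free abelian.
\item For some $o\in L$ and all $g,h\in A$, we have $go\leq ho$ if and only if $g^{-1}h\in A^+$.
\end{itemize}
Moreover, the pure Artin group is a retract of a weak Garside group of infinite type, which acts freely on $L$.
\end{mthm}

The proof only uses the shape of the chambers. Let $\A$ be a locally finite affine arrangement with finitely many directions, such that the distances between consecutive parallel hyperplanes are bounded. We say that $\A$ is \emph{simplicial at infinity} if, for every linear subspace, the hyperplanes parallel to it form a product of arrangements whose chambers are simplices (see Definition~\ref{def:sai}). Euclidean reflection arrangements and all their restrictions have this property. Let $M(\A)$ denote the complement of the complexified arrangement.

\begin{mthm}[Theorems~\ref{thm:lattice} and~\ref{thm:retract}]\label{mthm:retract}
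If $\A$ is simplicial at infinity, then $M(\A)$ is a homotopy retract of the classifying space of a Garside groupoid. In particular, $\pi_1(M(\A))$ is a retract of a group acting freely on a Helly graph.
\end{mthm}

Since a homotopy retract of an aspherical space is aspherical, we deduce the following.

\begin{mcor}\label{mcor:kpi1}
If $\A$ is simplicial at infinity, then $M(\A)$ is aspherical.
\end{mcor}

For Euclidean reflection arrangements, the conclusion of Corollary~\ref{mcor:kpi1} is a theorem of Paolini and Salvetti (see~\cite{ps}), and a proof of the $K(\pi,1)$ conjecture for all Artin groups has recently been announced in~\cite{openai}. In the reflection case, what is new is the retraction, and the fact that Deligne's method applies uniformly. Other affine $K(\pi,1)$ arrangements, locally modelled on specific finite ones, were found by Goldman and Huang using injective metrics (see~\cite{gh}). Haettel and Huang proved that $A\times\Z$ is a Garside group for some Artin groups $A$, including those of type $\tilde A_n$ (see~\cite{hh}).

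Let us describe the idea. The position of a chamber with respect to a family of parallel hyperplanes is an interval of the real line. We allow this position to run off to infinity and to come back from the other side. The element $\Delta$ consists in one full turn in each family. While a family is at infinity, we remember the direction in which it is turning. This direction becomes the sign of an imaginary part in $M(\A)$, and this is what defines the retraction. The main work is to show that the divisors of $\Delta$ form a lattice.

When the base object is a chamber of a reflection arrangement, these divisors correspond to Dyer's extended weak order (see~\cite{dyer}), which Barkley and Speyer proved to be a lattice in affine types (see~\cite{bs}). We need the lattice property for all base objects, including those at infinity, and we do not use their result. Our local confluence argument follows Bj\"orner, Edelman and Ziegler (see~\cite{bez}).

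There are two limits to these results. Our Helly graphs are not locally finite, so we do not prove that Euclidean Artin groups are biautomatic. Also, an arrangement whose chambers are simplices need not be simplicial at infinity (see Section~\ref{sec:sai}), and we do not settle the $K(\pi,1)$ problem for all such arrangements.

\subsection*{Structure of the article}

Section~\ref{sec:review} contains background on arrangements and Garside germs, and the geometric consequences of being simplicial at infinity. In Section~\ref{sec:objects}, we define generalized chambers and their intervals. In Section~\ref{sec:lattice}, we prove that these intervals are lattices. In Section~\ref{sec:retraction}, we construct the retraction. Section~\ref{sec:artin} is the application to Artin groups.

\section{Review of affine arrangements and Garside germs}\label{sec:review}

\subsection{Arrangements and the weak order}

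Let $V$ be a finite-dimensional real vector space, and let $\Phi$ be a finite spanning set of pairwise non-proportional nonzero linear forms on $V$. For each $\alpha\in\Phi$, fix a closed discrete set $Z_\alpha\subset\R$. The components of $\R\sm Z_\alpha$ are the \emph{gaps} of $\alpha$, and we always assume that their lengths are bounded. The arrangement $\A$ consists of the \emph{walls} $\{\alpha=c\}$, for $\alpha\in\Phi$ and $c\in Z_\alpha$. We write
$$M(\A)=\{z\in V\otimes\C \mid \forall\alpha\in\Phi,\ \alpha(z)\notin Z_\alpha\}.$$

Let $\A_0$ be the finite arrangement $\{\ker\alpha\}_{\alpha\in\Phi}$. We identify a face $F$ of $\A_0$ with its sign vector $\Phi\to\{-,0,+\}$. A \emph{flat} is the zero set $K\subset\Phi$ of a face. It defines an arrangement $\A_K$ in $V_K=V/\bigcap_{\alpha\in K}\ker\alpha$, made of the walls with direction in $K$. If $F$ has zero set $K$ and $v\in V_K$, we denote by $F\circ v$ the face which agrees with $F$ outside $K$ and has signs $\sgn\alpha(v)$ on $K$.

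The \emph{components} of a flat $K$ are the parts $K_i$ of the finest partition of $K$ such that $V_K=\prod V_{K_i}$. Then $\A_K$ is the product of the $\A_{K_i}$. The flat is \emph{connected} if it has one component. A connected flat contained in $K$ lies in a component of $K$. A function $\eps:K\to\{\pm\}$ which is constant on components defines a linear involution of $V_K$, also denoted $\eps$, with $\alpha(\eps v)=\eps(\alpha)\alpha(v)$.

The \emph{weak order} based at a chamber $P$ is the inclusion order on the sets of walls separating chambers from $P$. Suppose that a chamber $P'$ has two upper covers, across two facets which share a face of codimension $2$. Then $P$ and $P'$ lie in the same sector around this face. So the chamber opposite to $P'$ across this face is the join of the two covers. We call it their \emph{local join}. In a product of simplices, two facets share a face of codimension $2$ unless they are the two ends of a factor of dimension $1$.

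\begin{lem}\label{lem:confluence}
Let $Q$ be a lower set of chambers for the weak order. Assume that whenever two upper covers of a chamber lie in $Q$, their local join exists and lies in $Q$. Then any maximal element $P^*$ of $Q$ is its greatest element.
\end{lem}

\begin{proof}
It suffices to show that, for $P'\leq P^*$, every upper cover of $P'$ in $Q$ is below $P^*$. We use induction on the distance from $P'$ to $P^*$. There is nothing to prove if $P'=P^*$. Otherwise, choose an upper cover $P_1\leq P^*$ of $P'$, and let $P_2\in Q$ be another one. Their local join is reached from $P_1$ by a chain of covers in $Q$. By induction, the successive terms of this chain are below $P^*$. Hence $P_2\leq P^*$.
\end{proof}

\subsection{Arrangements which are simplicial at infinity}\label{sec:sai}

\begin{defi}\label{def:sai}
The arrangement $\A$ is \emph{simplicial at infinity} if, for every connected flat $K$, the chambers of $\A_K$ are simplices.
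\end{defi}

\begin{exes}\
\begin{itemize}
\item Let $\Phi$ be the set of positive roots of a crystallographic root system, and let $Z_\alpha=\Z$. Each connected flat comes from an irreducible root subsystem, whose alcoves are simplices. So Euclidean reflection arrangements are simplicial at infinity.
\item The property passes to the restriction of $\A$ to an intersection of walls. Indeed, each arrangement associated with a flat of the restriction is a restriction of some $\A_K$, and faces of simplices are simplices.
\item In $\R^3$, consider the walls $x_i\pm x_j\in2\Z$ for $i<j$, and $x_1\in2\Z$. The chambers are alcoves of type $\tilde D_3$ or halves of such alcoves, so they are simplices. The flat $K=\{x_1,x_1+x_2,x_1-x_2\}$ is connected, but some chambers of $\A_K$ are squares. So this arrangement is not simplicial at infinity.
\end{itemize}
\end{exes}

From now on, we assume that $\A$ is simplicial at infinity.

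\begin{pro}\label{pro:A0}
The arrangement $\A_0$ is simplicial.
\end{pro}

\begin{proof}
Let $D$ be a closed chamber of $\A_0$, and orient all forms to be non-negative on $D$. Write $x\preceq z$ if $z-x\in D$. Fix a generic vector $g$. For $p\in V$, let $C(p)$ be the chamber of $\A$ containing $p+sg$ for small $s>0$. We use the weak order based at $C(0)$. If $0\preceq x\preceq z$, then $C(x)\leq C(z)$.

Fix $x,y\in D$ and $t>0$. The chambers $C(tx)$ and $C(ty)$ have the upper bound $C(tx+ty)$. Let $Q$ be the finite set of chambers lying below all their common upper bounds. Two upper covers in $Q$ of a same chamber have a common upper bound, so the corresponding facets are not parallel, and their local join lies in $Q$. By Lemma~\ref{lem:confluence}, $Q$ has a greatest element. Choose a point $p_t$ in this chamber, and let $w$ bound the lengths of the gaps. For all $z\succeq x,y$ and all $\alpha\in\Phi$, we have
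$$t\max(\alpha(x),\alpha(y))-w\leq\alpha(p_t)\leq t\alpha(z)+w.$$
So any limit point of $p_t/t$, as $t\to\infty$, is a least upper bound of $x$ and $y$ for $\preceq$. Hence $(V,\preceq)$ is a finite-dimensional vector lattice with closed positive cone. By Yudin's theorem (see~\cite{at}), this cone is simplicial.
\end{proof}

As a consequence, the closed faces of $\A_0$ are simplicial cones, and each flat $K$ defines a simplicial finite arrangement in $V_K$. If $K$ is the zero set of a face of a chamber $C$ of $\A_0$, the walls of $C$ belonging to $K$ form a basis of $V_K^*$.

The next lemma uses the fact that the chambers are simplices, and not only products of simplices.

\begin{lem}\label{lem:line}
Let $K$ be a connected flat with $r=\dim V_K\geq2$. Let $\ell\subset V_K$ be a line which is an intersection of kernels of elements of $K$, and let $T=\{\alpha\in K\mid\alpha(\ell)\neq0\}$.
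\begin{enumerate}
\item The set $T$ spans $V_K^*$.
\item For each chamber $P$ of $\A_K$, there is a point $q\in\overline P$ with the following property. If $P'$ is a chamber with the same gap as $P$ for each $\alpha\in T$, then every wall separating $P$ from $P'$ contains $q$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Assume that $T$ vanishes on some $v\neq0$. Choose $e_1\in\ell\sm\{0\}$, and a closed chamber of the finite arrangement of $K$ containing $e_1+sv$ for small $s\geq0$. Let $e_1,\dots,e_r$ generate its rays, and write $v=\sum a_ie_i$. Then $a_i\geq0$ for $i\geq2$. The wall opposite to $e_1$ belongs to $T$, so $a_1=0$. Choose $i$ with $a_i>0$.

Some affine plane parallel to $\R e_1+\R e_i$ is an intersection of walls of $\A_K$, so it is tiled by triangles. Hence some $\gamma\in K$ vanishes neither on $e_1$ nor on $e_i$. Then $\gamma\in T$. Since $\gamma$ has constant sign on the open chamber, we have $\gamma(v)\neq0$, which is a contradiction.

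2. At most $r-1$ facets of the simplex $P$ are parallel to $\ell$. Their intersection is a face $\varphi$ of $P$ whose direction contains $\ell$, with $\varphi=\overline P$ if there are none. No facet of $\varphi$ is parallel to $\ell$. Let $P''$ be any chamber having $\varphi$ as a face. A facet of $P''$ which does not contain $\varphi$ meets it in a facet of $\varphi$, so it is not parallel to $\ell$. Thus a gallery starting at $P$ and crossing only walls parallel to $\ell$ crosses only walls containing $\varphi$. This applies to a minimal gallery from $P$ to $P'$, so any $q\in\varphi$ works.
\end{proof}

\subsection{Garside germs}

Let $\mathcal O$ be a set with an involution $b\mapsto-b$. Assume that, for each $b\in\mathcal O$, we are given a subset $I_b\subset\mathcal O$ with a partial order, such that the following hold.
\begin{itemize}
\item[(G1)] The poset $I_b$ has minimum $b$ and maximum $-b$. For each $x\in I_b$, we have $-b\in I_x$, and the interval $[x,-b]$ is the same poset in $I_b$ and in $I_x$.
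\item[(G2)] The involution induces an isomorphism from $I_b$ to $I_{-b}$.
\item[(G3)] Each $I_b$ is a complete lattice.
\end{itemize}
Call \emph{simple} a pair $(b,x)$ with $x\in I_b$. Let $\mathcal C$ be the category generated by the simples, where $(b,b)$ is an identity, with relations $(b,x)(x,y)=(b,y)$ for $x\leq y$ in $I_b$. Let $\mathcal G$ be its enveloping groupoid, and let $\Delta$ denote the simples $(b,-b)$.

Fix $o\in\mathcal O$. Let $L$ be the set of morphisms of $\mathcal G$ with source $o$, and write $x\leq y$ if $x^{-1}y\in\mathcal C$. Let $\pi=\mathcal G(o,o)$, which acts freely on $L$. In this article, \emph{Garside groupoid} and \emph{weak Garside group of infinite type} refer to $\mathcal G$ and $\pi$, with no finiteness or Noetherian assumption.

Let $\tilde N$ be the simplicial complex with vertex set $L$, whose simplices are the chains $x_0<\dots<x_k\leq x_0\Delta$. The simplices of $N=\pi\backslash\tilde N$ are the chains $b_0<\dots<b_k$ in $I_{b_0}$, for $b_0$ in the connected component of $o$.

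The following statement is standard, see~\cite{bessis}, \cite{cmw} and~\cite{foundations}. We include the argument, since our categories are not Noetherian.

\begin{thm}\label{thm:garside}
The category $\mathcal C$ embeds in $\mathcal G$, and $L$ is a lattice in which every non-empty subset with an upper bound has a join. The complex $\tilde N$ is contractible. Joining $x$ and $y$ when $x\Delta^{-1}\leq y\leq x\Delta$ defines a Helly graph on $L$.
\end{thm}

\begin{proof}
By (G1), the simples form an associative and cancellative germ. Given simples $(b,x)$ and $(x,y)$, the prefixes $(x,u)$ of $(x,y)$ such that $(b,x)(x,u)$ is defined in the germ have a greatest element, namely $u=y\wedge(-b)$ in $I_x$. By the characterization of Garside germs (see~\cite[Chapter~VI, Section~2]{foundations}), the germ embeds in $\mathcal C$, the category $\mathcal C$ is left-cancellative, and the simples form a Garside family. In particular, each morphism has a greatest simple prefix, its \emph{head}. There are no non-trivial invertible morphisms.

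By (G2), the involution defines an automorphism $\phi$ of $\mathcal C$, and $g\Delta=\Delta\phi(g)$. Every morphism is a prefix of a power of $\Delta$. It follows that $\mathcal C$ is right-cancellative and satisfies Ore's condition, so it embeds in $\mathcal G$. Moreover, $x\mapsto x\Delta$ generates an increasing cofinal action of $\Z$ on $L$.

By the existence of heads, joins in $I_b$ are joins in $\mathcal C$. Filling a grid with such joins, we see that any two morphisms with the same source have a join. Now let $(g_i)$ be a non-empty family of morphisms with the same source. Let $s_1$ be the meet of their heads, let $s_2$ be the meet of the heads of the $s_1^{-1}g_i$, and so on. The sequence $(s_j)$ is greedy, and its partial products are prefixes of a fixed power of $\Delta$. So it is eventually trivial. Let $m$ be its product. If $h$ is a common prefix of the $g_i$, then $m^{-1}(m\vee h)$ has trivial head, so $h\leq m$. Thus every non-empty subset of $L$ with a lower bound has a meet, and the statement about joins follows. The graph is Helly by~\cite[Theorem~2.1]{haettel}.

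For $t\in\Z$, let $r_t(x)=x\wedge\Delta^t$. For any simplex $x_0<\dots<x_k$ of $\tilde N$ and any $i$, we have
$$r_t(x_0)\leq\dots\leq r_t(x_i)\leq r_{t+1}(x_i)\leq\dots\leq r_{t+1}(x_k)\leq r_t(x_0)\Delta.$$
So the maps $r_t$ are simplicial, and $r_t$ is homotopic to $r_{t+1}$. On a finite subcomplex, $r_t$ is the identity for $t\gg0$ and is constant for $t\ll0$. Hence $\tilde N$ is contractible.
\end{proof}

\section{Chambers at infinity}\label{sec:objects}

\subsection{States of a direction}

Fix $\alpha\in\Phi$. A \emph{finite state} of $\alpha$ is a pair $(I,\eta)$, where $I$ is a gap and $\eta\in\{\pm\}$. The finite states with a given $\eta$ form the \emph{sheet} $\eta$. An \emph{infinite state} is a pair of signs $(f,g)$. The \emph{strata} are the two sheets and the four infinite states. We set $-(I,\eta)=(I,-\eta)$ and $-(f,g)=(f,-g)$.

For each sign $f$, the \emph{circle of direction $f$} is the cyclically ordered set
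$$\text{sheet }+,\qquad(f,f),\qquad\text{sheet }-,\qquad(f,-f),$$
where each sheet is run through from $-f\infty$ to $f\infty$. So one leaves the sheet $\eta$ through the state $(f,\eta f)$, and from the state $(f,g)$ one enters the sheet $-fg$.

For a state $s$, let $[s,-s]$ be the union of the half-circles going from $s$ to $-s$, each with its linear order. If $s$ is infinite, there is one half-circle. If $s$ is finite, there are two, and they only share their ends. For instance, the half-circle of direction $+$ from $(I,\eta)$ runs through the gaps above $I$ in the sheet $\eta$, then the state $(+,\eta)$, then the gaps below $I$ in the sheet $-\eta$. The posets $[s,-s]$ are complete lattices, and they satisfy (G1) and (G2).

\subsection{Generalized chambers}

\begin{defi}
A \emph{generalized chamber} is a quadruple $b=(F,G,P,\eps)$, where:
\begin{itemize}
\item $F$ and $G$ are faces of $\A_0$ with the same zero set $K$,
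\item $P$ is a chamber of $\A_K$,
\item $\eps:K\to\{\pm\}$ is constant on the components of $K$.
\end{itemize}
Its state $b_\alpha$ is $(F(\alpha),G(\alpha))$ if $\alpha\notin K$. If $\alpha\in K$, it is $(I,\eps(\alpha))$, where $I$ is the gap containing $\alpha(P)$.
\end{defi}

A generalized chamber is determined by its states. We identify a chamber $P$ of $\A$ with $(0,0,P,+)$. Let $\mathcal O$ be the set of generalized chambers, let $-b=(F,-G,P,-\eps)$, and let
$$I_b=\{y\in\mathcal O\mid\forall\alpha\in\Phi,\ y_\alpha\in[b_\alpha,-b_\alpha]\},$$
with the componentwise order. Properties (G1) and (G2) hold because they hold for each $\alpha$.

In the rest of this section, we fix $b=(F,G,P,\eps)$, with zero set $K$. For $y\in I_b$, we write $F_y,G_y,P_y,\eps_y,K_y$ for the corresponding data. We say that $\alpha$ is \emph{idle} in $y$ if $y_\alpha=b_\alpha$, and \emph{complete} in $y$ if $y_\alpha=-b_\alpha$. For $\alpha\notin K$, the sign $G_y(\alpha)G(\alpha)$ is $+$, $0$ or $-$ according to whether $\alpha$ is idle, has a finite state, or is complete.

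We say that $y\in I_b$ is \emph{early} if each $y_\alpha$ is in the same stratum as $b_\alpha$, and \emph{late} otherwise. The early elements are the $(F,G,P',\eps)$, where $P'$ is any chamber of $\A_K$. We identify them with these chambers. Their order is the weak order based at $P$.

\subsection{Rays, jumps and entries}

We will use three kinds of late elements.

For $v\in V_K\sm\{0\}$, the \emph{ray} $b[v]$ is obtained by sending each $\alpha\in K$ with $\alpha(v)\neq0$ to the infinite state of direction $\sgn\alpha(v)$ in $[b_\alpha,-b_\alpha]$, all other forms being idle. It is a generalized chamber, with faces $F\circ v$ and $G\circ\eps v$. If $v$ is in the closure of the face of $v'$ in the finite arrangement of $K$, then $b[v]\leq b[v']$.

A \emph{side} of $G$ is a flat $J$ which is the zero set of a facet $G_J$ of $\overline G$. The \emph{jump} across $J$ is the element in which the forms of $J\sm K$ are complete, all other forms being idle. It is the generalized chamber $(F,G^J,P,\eps)$, where $G^J$ is the face adjacent to $G$ along $G_J$.

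An \emph{entry} into $J$ is an element $e\in I_b$ with $K_e=J$, in which all forms outside $J\sm K$ are idle. Entries need not exist. If they exist, they all have the same $F_e$, $G_e$ and $\eps_e$, and $P_e$ can be any chamber of $\A_J$ lying over $P$.

We will often take such a chamber \emph{far back}. This means that we translate a point lying over $P$ by $-tx$, with $x\in F$ and $t$ large. The states in $K$ do not change, while the finite states outside $K$ become as small as we wish. In particular, any two entries into $J$ are above a third one. They are also below the jump across $J$.

\begin{lem}\label{lem:basic}
Every late $y\in I_b$ is above a ray, a jump or an entry.
\end{lem}

\begin{proof}
If $K\not\subset K_y$, let $v$ be the image in $V_K$ of a vector of $F_y$. Then $v\neq0$ and $b[v]\leq y$.

Assume that $K\subset K_y$. Then $\eps_y$ is constant on each component of $K$. Suppose that $\eps_y=-\eps$ on a component $K_1$. Choose distinct points $p,p'\in V_{K_1}$ in the images of $P$ and $P_y$. If $\alpha\in K_1$ and $\alpha(p-p')$ has sign $f\neq0$, then $y_\alpha$ is in the last part of the half-circle of direction $f$. So $b[p-p']\leq y$.

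Finally, assume that $\eps_y=\eps$ on $K$. Since $y$ is late, we have $G_y\neq G$. Both faces vanish on $K$, so there is a side $J$ of $G$ such that $G_yG\leq0$ on $J\sm K$. If this sign is negative, then $y$ is above the jump across $J$.

If it is zero, then $J\subset K_y$. We have $F_y=F$ outside $K_y$, and $F=-\eps_yG$ on $K_y\sm K$. So for $x\in G_J$, the face $F'=F_y\circ(-\eps_yx)$ vanishes on $J$ and agrees with $F$ elsewhere. If $P'$ is a chamber of $\A_J$ far back over $P$, then $(F',G_J,P',\eps_y|_J)$ is an entry below $y$.
\end{proof}

\section{The lattice property}\label{sec:lattice}

We keep the notation $b=(F,G,P,\eps)$ and $K$. We first construct local joins of early elements, and then of jumps and entries.

\begin{lem}\label{lem:pencil}
Let $c\in I_b$. If two upper covers of an early element are below $c$ and have a local join, then this local join is below $c$.
\end{lem}

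\begin{proof}
For $y\in I_b$, give a sign to each wall $\{\alpha=a\}$ of $\A_K$. It is $\eta\,\sgn(I-a)$ if $y_\alpha=(I,\eta)$, and it is $g$ if $y_\alpha=(f,g)$. Let $S(y)$ be the set of walls whose signs for $y$ and for $b$ differ. By the description of the half-circles, an early element $y$ is below $c$ if and only if $S(y)\subset S(c)$.

Consider the pencil of walls through the face of codimension $2$ defining the local join. We must show that it is contained in $S(c)$, knowing that the two walls bounding the sector of $P$ are. We may assume that the pencil has at least three walls. Then its directions span a connected flat $K'$ of rank $2$, on which $\eps$ is constant.

The function $\eps_c$ is constant on $K'\cap K_c$, which is empty, a single form or $K'$. Let $\eta$ be its value, with $\eta=+$ in the empty case. Choose $p$ over $P_c$ and $x\in G_c$. For $t$ large, the signs of $c$ on the pencil are $\eta$ times the signs of the point $p+t\eta x$. So they are the signs of a sector of the pencil. Therefore $S(c)$ meets the pencil in the set of walls separating the sector of $P$ from some sector. Since it contains both walls bounding the sector of $P$, it contains the whole pencil.
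\end{proof}

\begin{lem}\label{lem:sides}
Let $c,d\in I_b$, and let $J,J'$ be distinct sides of $G$. Assume that, for each of $J$ and $J'$, the jump or some entry is below $c$ and $d$. Then some common lower bound of $c$ and $d$ is above a jump or an entry for $J$, and also above a jump or an entry for $J'$.
\end{lem}

\begin{proof}
Let $J''$ be the flat spanned by $J$ and $J'$. By Proposition~\ref{pro:A0}, it is the zero set of a face $G''$ of codimension $2$ in $\overline G$.

We claim that, for $y\in\{c,d\}$, no form of $J''\sm K$ is idle in $y$. We also claim that, if the forms of $J'\sm K$ are complete in $y$, then so are those of $J''\sm J$. Let $x\in G_y$, and choose a chamber $C=G\circ u$ of $\A_0$, with $u$ generic and close to the image of $-x$ in $V_K$. Orient all forms to be positive on $C$. The walls of $C$ in $J''$ consist of a basis of $K$, a form $\alpha\in J\sm K$ and a form $\alpha'\in J'\sm K$. They are all non-positive at $x$. Each $\gamma\in J''$ is a non-negative combination of them, so $\gamma(x)\leq0$. If $\gamma\notin J$, the coefficient of $\alpha'$ is positive, so $\alpha'(x)<0$ implies $\gamma(x)<0$. This proves both claims.

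\medskip

\textbf{First case:} one of the two jumps, say across $J'$, is below $c$ and $d$. Let $e\leq c,d$ be the jump or an entry for $J$. Let $w$ be obtained from $e$ by making the forms of $J''\sm J$ complete. This only changes $G_e$, and the new sign vector is a face. Indeed, it is $G''\circ(-x)$, with $x\in G$ if $e$ is a jump, and $x\in G_J$ if $e$ is an entry. So $w\in I_b$. It is above $e$ and above the jump across $J'$, and $w\leq c,d$ by the claims.

\medskip

\textbf{Second case:} there are entries into both $J$ and $J'$. Then $J$ and $J'$ are zero sets of facets of $\overline F$, so $J''$ is the zero set of a face $F''$ of $\overline F$. Define $\eps''$ on $J''$ to be $\eps$ on $K$, and $-FG$ on $J''\sm K$. We will prove that $\eps''$ is constant on the components of $J''$. Since entries exist, we know that it is constant on the components of $J$, and on those of $J'$.

Choose a generic $u\in V_K$, and let $C=G\circ u$ and $C'=F\circ(-\eps u)$. On $J''$, we have $C'=-\eps''C$. The chambers defined by $C$ and $C'$ in $V_J$ are exchanged by the involution $-\eps''$, which preserves each hyperplane. So they have the same walls, and the same holds in $V_{J'}$. Hence $C$ and $C'$ have the same set $B$ of walls in $J''$, which is a basis.

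Write $\gamma\in J''$ in the basis $B$. Its nonzero coefficients all have the same sign when $B$ is oriented by $C$, and also when $B$ is oriented by $C'$. So $\eps''$ is constant on the support of $\gamma$, with value $\eps''(\gamma)$. The two level sets of $\eps''$ therefore span complementary subspaces, as required.

We can now set $w=(F'',G'',P'',\eps'')$, where $P''$ is a chamber of $\A_{J''}$ far back over $P$. Then $w\in I_b$, and $w\leq c,d$ by the first claim. All entries into $J$ or $J'$ which are far enough back are below $w$.
\end{proof}

\begin{thm}\label{thm:lattice}
For every generalized chamber $b$, the poset $I_b$ is a complete lattice.
\end{thm}

\begin{proof}
Fix $c,d\in I_b$, and let $\Lambda$ be the set of their common lower bounds. We first prove that $\Lambda$ has a greatest element. Let $m_\alpha=c_\alpha\wedge d_\alpha$, so that $\Lambda=\{y\in I_b\mid\forall\alpha,\ y_\alpha\leq m_\alpha\}$. We argue by induction on the sum, over $\alpha\in\Phi$, of the number of strata met by the interval $[b_\alpha,m_\alpha]$.

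Let $u\in\Lambda$ be late. By (G1), the elements of $\Lambda$ above $u$ are the common lower bounds of $c$ and $d$ in $I_u$. Replacing $b$ with $u$ decreases the above sum. So these elements have a greatest one, which we denote by $\mu(u)$. Comparable late elements of $\Lambda$ have the same image under $\mu$. It is therefore enough to prove one of the following:
\begin{itemize}
\item all elements of $\Lambda$ are early, and there is a greatest one;
\item the map $\mu$ is constant, and each early element of $\Lambda$ is below a late one.
\end{itemize}

Let $Q$ be the set of early elements of $\Lambda$. It is the set of chambers of $\A_K$ contained in a convex polyhedron, defined by one interval for each $\alpha\in K$. Let $R\subset V_K$ be the recession cone of this polyhedron. It is a union of faces of the finite arrangement of $K$, and it is a product over the components of $K$. The set $Q$ is infinite if and only if $R\neq\{0\}$. For $v\neq0$, we have $b[v]\in\Lambda$ if and only if $v\in R$.

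\medskip

\textbf{First case:} $\Lambda$ contains a jump or an entry. The jump and the entries for a given side which belong to $\Lambda$ have the same image under $\mu$. By Lemma~\ref{lem:sides}, this image $\mu_0$ does not depend on the side.

Let $P'\in Q$. If $\Lambda$ contains the jump across $J$, it contains $(F,G^J,P',\eps)$, which is above this jump and above $P'$. If $\Lambda$ contains an entry $e$ into $J$, replace $P_e$ with a chamber far back over $P'$. We get an element of $\Lambda$ which is above $P'$, and above some entry. In both cases, $\mu_0\geq P'$.

Let $v\in R\sm\{0\}$. The state of $b[v]$ at each $\alpha$ is at most the supremum of the states of the elements of $Q$, so $b[v]\leq\mu_0$. Hence $\mu(b[v])=\mu_0$. By Lemma~\ref{lem:basic}, $\mu$ is constant, and we are done.

\medskip

\textbf{Second case:} $\Lambda$ contains no jump and no entry. By Lemma~\ref{lem:basic}, each late element of $\Lambda$ is above a ray $b[v]$ with $v\in R$.

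Call $\alpha\in K$ \emph{free} if $\{\alpha\}$ is a component of $K$ and $m_\alpha=-b_\alpha$. Suppose that two upper covers of a chamber lie in $Q$ and have no local join. Then they cross the two ends of a factor of dimension $1$, and the corresponding form is free. So, by Lemma~\ref{lem:pencil}, the hypothesis of Lemma~\ref{lem:confluence} holds for $Q$ when there is no free form. If there is a free form, then $Q$ has no maximal element.

If $R=\{0\}$, then $\Lambda=Q$ is finite, and Lemma~\ref{lem:confluence} gives a greatest element. Assume now that $R\neq\{0\}$. Then $Q$ is infinite, so it has no maximal element. For each $P'\in Q$, the elements of $Q$ above $P'$ thus form an infinite set. Taking $P'$ as base, we find a ray above $P'$ in $\Lambda$. So each early element of $\Lambda$ is below a late one.

It remains to see that $\mu(b[v])$ does not depend on $v\in R\sm\{0\}$. If $R$ is not a line, then $R\sm\{0\}$ is a connected union of faces, and the conclusion follows since incident faces give comparable rays.

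Assume that $R$ is a line $\ell$. It is contained in the factor $V_{K_1}$, for some component $K_1$ of $K$. The forms of $T=\{\alpha\in K_1\mid\alpha(\ell)\neq0\}$ are complete in $c$ and in $d$. If $K_1$ is a single form, changing the sign of $\eps$ on $K_1$ gives an element of $\Lambda$ above both rays, and we are done.

We will show that $K_1$ cannot have rank at least $2$. Otherwise, by Lemma~\ref{lem:line}, the flat $K_c$ contains $K_1$. Then $\eps_c=-\eps$ on $K_1$, and $P_c$ has the same gaps as $P$ on $T$. The same holds for $d$. Work in $V_{K_1}$, let $q$ be the point given by Lemma~\ref{lem:line}, and let $p\in P$. Consider $\alpha\in K_1$. If $P_c$ and $P$ have the same gap, then $\alpha$ is complete in $c$. If not, they are separated by a wall through $q$, so $c_\alpha$ is in the last part of the half-circle of direction $\sgn\alpha(p-q)$. Hence $b[p-q]\leq c$, and similarly $b[p-q]\leq d$. So $R$ contains the open subset $P-q$ of $V_{K_1}$, which is a contradiction.

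\medskip

We have proved that $I_b$ has finite meets. It is countable and bounded, so it remains to show that the componentwise infimum of a decreasing sequence $(y_k)$ is a generalized chamber. After dropping finitely many terms, we may write $y_k=(F',G',P_k,\eps')$. For each $\alpha$ in the zero set $K'$, either the gap of $P_k$ is eventually constant, or it tends to $s_\alpha\infty$ for some sign $s_\alpha$. In the latter case, the infimum of the states is $(-s_\alpha,\eps'(\alpha)s_\alpha)$.

No non-trivial non-negative combination of the forms $s_\alpha\alpha$ is bounded along $(P_k)$. By Farkas' lemma, there is $v\in V_{K'}$ on which the forms of the first kind vanish, and such that $\sgn\alpha(v)=s_\alpha$ for the others. So the infimum is a generalized chamber, with faces $F'\circ(-v)$ and $G'\circ\eps'v$.
\end{proof}

\section{The retraction onto the hyperplane complement}\label{sec:retraction}

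By Theorem~\ref{thm:lattice}, we may apply Theorem~\ref{thm:garside}, with base object a chamber $o$ of $\A$. We obtain a lattice $L$, a group $\pi$ and an aspherical complex $N$. We will compare $N$ with $M=M(\A)$, using the carrier lemma. Recall that a \emph{carrier} assigns to each cell of a regular cell complex a contractible subset of a space, compatibly with inclusions of cells. There is a map sending each cell into its carrier, and any two such maps are homotopic.

Let $\beta=(b_0<\dots<b_k)$ be a simplex of $N$. Say that $\alpha$ is \emph{static} if the states $(b_i)_\alpha$ are all finite and have the same gap. Otherwise they lie on exactly one half-circle starting at $(b_0)_\alpha$, and we denote its direction by $f_\alpha$. A form which is not static for a face of $\beta$ is not static for $\beta$, and has the same direction for both.

\begin{lem}\label{lem:direction}
There is $v\in V$ such that $\sgn\alpha(v)=f_\alpha$ for every non-static $\alpha$.
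\end{lem}

\begin{proof}
Write $b_i=(F_i,G_i,P_i,\eps_i)$, and let $K^*$ be the intersection of the zero sets of the $F_i$. A sum of vectors $x_i\in F_i$ vanishes on $K^*$, and has sign $f_\alpha$ at each $\alpha\notin K^*$. So it suffices to find a suitable vector in $V_{K^*}$, and we may work with one component $K_1$ of $K^*$. Choose $p_i\in V_{K_1}$ in the image of $P_i$.

The sign $\eps_i$ is constant on $K_1$, and it changes at most once along $\beta$. If it does not change, we take $p_k-p_0$. Assume that it changes between $b_i$ and $b_{i+1}$. For a non-static $\alpha\in K_1$, the successive gaps $I_0,\dots,I_k$ satisfy
$$I_{i+1}\leq\dots\leq I_k\leq I_0\leq\dots\leq I_i$$
in the direction $f_\alpha$, and they are not all equal. So we take $p_i-p_{i+1}$.
\end{proof}

Let $R_\alpha(\beta)\subset\C$ be the union of the vertical strips $I+i\R$, where $I$ ranges over the gaps of the finite states $(b_j)_\alpha$. If $\alpha$ is not static, add to it the half-plane $\{f_\alpha\operatorname{Im}>0\}$. This set avoids $Z_\alpha$, so
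$$U(\beta)=\{z\in V\otimes\C\mid\forall\alpha\in\Phi,\ \alpha(z)\in R_\alpha(\beta)\}$$
is an open subset of $M$. If $\beta'$ is a face of $\beta$, then $U(\beta')\subset U(\beta)$.

\begin{lem}\label{lem:carrier}
The set $U(\beta)$ is contractible.
\end{lem}

\begin{proof}
Let $v$ be given by Lemma~\ref{lem:direction}. Let $U'\subset U(\beta)$ be defined by asking that $\alpha(z)$ lies in the strip for static $\alpha$, and in the half-plane for non-static $\alpha$. This set is convex. It contains $p+iv$ for any $p$ over $P_0$. The translations $z\mapsto z+itv$, for $t\geq0$, map $U(\beta)$ into itself, and push any compact subset into $U'$. So the open set $U(\beta)$ has trivial homotopy groups.
\end{proof}

The carrier lemma now gives a map $\rho:N\to M$ sending each simplex $\beta$ into $U(\beta)$.

\begin{thm}\label{thm:retract}
The map $\rho$ has a right homotopy inverse. In particular, $M$ is aspherical, and $\pi_1(M)$ is a retract of $\pi$.
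\end{thm}

\begin{proof}
Let $S$ be the Salvetti complex of $\A$ (see~\cite{salvetti}, and also~\cite{paris}). Its cells are the pairs $(\varphi,C)$, where $C$ is a chamber and $\varphi$ is a face of $C$. The faces of this cell are the pairs $(\varphi',C')$, where $\varphi\subset\overline{\varphi'}$ and $C'$ is the chamber adjacent to $\varphi'$ closest to $C$. Let $w_\varphi$ be the barycentre of $\varphi$. Send the barycentre of the cell $(\varphi,C)$ to $w_\varphi+i(w_\varphi-w_C)$, and extend affinely on the barycentric subdivision. By Salvetti's theorem, this defines a homotopy equivalence $\iota:S\to M$.

Let $C^\varphi$ be the chamber opposite to $C$ across $\varphi$. The interval $[C,C^\varphi]$ of $I_C$ consists of the chambers adjacent to $\varphi$. Its order complex is a contractible subcomplex $N(\varphi,C)$ of $N$. These subcomplexes form a carrier on $S$, and we get a map $\sigma:S\to N$.

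Let $U(\varphi,C)$ be the set $U(\beta)$ associated with the edge $\beta=(C<C^\varphi)$, or with the vertex $C$ if $\varphi=C$. It is defined by the following conditions. If no wall of direction $\alpha$ contains $\varphi$, then $\operatorname{Re}\alpha(z)$ is in the gap of $\varphi$. If such a wall exists, then either $\operatorname{Re}\alpha(z)$ is in one of the two gaps adjacent to it, or $\operatorname{Im}\alpha(z)$ is nonzero and points across this wall, away from $C$.

By Lemma~\ref{lem:carrier}, these sets form a carrier on $S$. The set $U(\varphi,C)$ contains $U(\beta)$ for each simplex $\beta$ of $N(\varphi,C)$, so $\rho\circ\sigma$ sends each cell into its carrier. The same holds for $\iota$. Indeed, the real part of a point of $\iota(\varphi,C)$ lies in the open star of $\varphi$. If it lies on a wall, then the imaginary part points across this wall, away from $C$.

Hence $\rho\circ\sigma$ is homotopic to $\iota$. Since $N$ is aspherical, the theorem follows.
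\end{proof}

Together with Theorem~\ref{thm:garside}, this proves Theorem~\ref{mthm:retract} and Corollary~\ref{mcor:kpi1}.

\begin{rmk}
The retraction sends $\Delta$ to a trivial loop. The same holds for the full turn in a single component of a flat. These partial turns provide the joins that are missing when a flat has several components.
\end{rmk}

\section{Application to Euclidean Artin groups}\label{sec:artin}

Let $W$ be a Euclidean Coxeter group, and let $\A$ be its reflection arrangement. The group $W$ acts freely on $M$ and on $S$. The Artin group is $A=\pi_1(W\backslash M)$, and the pure Artin group is $\pi_1(M)$ (see~\cite{paris}). The standard generators of $A$ are represented by the edges $C\to C'$ of $S$, for adjacent chambers $C$ and $C'$.

Replacing $\alpha$ with $-\alpha$ only changes the names of the states: gaps are reflected, and $(f,g)$ becomes $(-f,-g)$. So the constructions of Section~\ref{sec:objects} only depend on $\A$, and $W$ acts on $N$. Let $\Gamma$ be the group of all lifts of elements of $W$ to $\tilde N$. It is an extension
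$$1\to\pi\to\Gamma\to W\to1,$$
and it acts on the lattice $L$, commuting with $\Delta$. We also denote by $o\in L$ the identity morphism of the base chamber.

\begin{thm}\label{thm:artin}
The group $A$ is a retract of $\Gamma$, and the pure Artin group is a retract of $\pi$. The action of $\Gamma$ on $L$ has finitely many orbits and free abelian stabilizers. For $g,h\in A$, we have $go\leq ho$ if and only if $g^{-1}h\in A^+$.
\end{thm}

\begin{proof}
Let $E$ be a contractible simplicial complex on which $W$ acts freely. Then $\Gamma$ is the fundamental group of $W\backslash(N\times E)$. All the carriers of Section~\ref{sec:retraction} are $W$-equivariant, and $W$ permutes freely the cells of $S$ and of $N\times E$. Applying the carrier lemma to one cell in each orbit, we get equivariant maps
$$S\to N\times E\to M,$$
whose composition is equivariantly homotopic to $\iota$. They induce morphisms $A\to\Gamma\to A$ whose composition is the identity. The statement for the pure group is Theorem~\ref{thm:retract}.

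The orbits and stabilizers of $\Gamma$ on $L$ are those of $W$ on the vertices of $N$. There are finitely many possibilities for $F$, $G$ and $\eps$. The reflections in the walls of $\A_K$ fix $F$ and $G$, and they generate a group which is transitive on the chambers of $\A_K$. So there are finitely many orbits.

Let $w\in W$ fix $(F,G,P,\eps)$. Its linear part fixes $F$, so it lies in the Weyl group of $K$. The translation part of $w$ is in the coroot lattice of $\Phi$, and the action of $w$ on $V_K$ may therefore involve a coweight of $K$. We use this to describe the stabilizer in the next paragraph.

The stabilizer of $(F,G,P,\eps)$ is a subgroup of $W$ containing no reflection. Indeed, a reflection fixing $F$ has its direction in $K$, so it moves $P$. Moreover, the stabilizer acts freely on the contractible set $U(b)\subset M$, where $b=(F,G,P,\eps)$, so it is torsion-free. Its image in the group of affine transformations of $V_K$ preserves $P$, so it is finite. The stabilizer is thus a discrete torsion-free group preserving the affine subspace $Y\subset V$ lying over the barycentre of $P$. The linear parts lie in the Weyl group of $K$, which acts trivially on the direction of $Y$. So the stabilizer acts on $Y$ by translations. The kernel of this action is finite, hence trivial. Therefore the stabilizer is free abelian.

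Finally, we compare the orders. The map $\sigma$ sends the edge $C\to C'$ of $S$ to the simple $(C,C')$. So $go\geq o$ for $g\in A^+$.

Conversely, for a simple $(b,y)$, let $\nu(b,y)$ be the sum, over $\alpha\in\Phi$, of the number of changes of stratum along a half-circle from $b_\alpha$ to $y_\alpha$. This number is well-defined, since both half-circles give $2$ when $y_\alpha=-b_\alpha$. It is additive on the relations, so it extends to a morphism $\nu:\mathcal G\to\Z$. It is non-negative on $\mathcal C$, and it vanishes on a simple $(b,y)$ exactly when $y$ is early.

Assume that $g\in A$ satisfies $go\geq o$. The morphism $go$ is a product of wall crossings $(C,C')$ and of their inverses, so $\nu(go)=0$. It is also a product of simples, each of which must then be early. Each of these joins two chambers of $\A$, and is the product of the wall crossings along a minimal gallery. So $go=g'o$ for some $g'\in A^+$. The stabilizer of $o$ in $\Gamma$ is trivial, and $A$ embeds in $\Gamma$, so $g=g'$.
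\end{proof}

Theorem~\ref{mthm:artin} follows from Theorems~\ref{thm:garside} and~\ref{thm:artin}.

\begin{thebibliography}{DDGKM15}

\bibitem[AT07]{at} C.~D. Aliprantis and R.~Tourky, \emph{Cones and duality}, Graduate Studies in Mathematics 84, AMS, 2007.

\bibitem[BS23]{bs} G.~T. Barkley and D.~E. Speyer, Affine extended weak order is a lattice, preprint, 2023.

\bibitem[Bes06]{bessis} D.~Bessis, Garside categories, periodic loops and cyclic sets, preprint, 2006.

\bibitem[BEZ90]{bez} A.~Bj\"orner, P.~H. Edelman and G.~M. Ziegler, Hyperplane arrangements with a lattice of regions, \emph{Discrete Comput. Geom.} 5 (1990), 263--288.

\bibitem[CMW04]{cmw} R.~Charney, J.~Meier and K.~Whittlesey, Bestvina's normal form complex and the homology of Garside groups, \emph{Geom. Dedicata} 105 (2004), 171--188.

\bibitem[DDGKM15]{foundations} P.~Dehornoy, F.~Digne, E.~Godelle, D.~Krammer and J.~Michel, \emph{Foundations of Garside theory}, EMS Tracts in Mathematics 22, 2015.

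\bibitem[Del72]{deligne} P.~Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, \emph{Invent. Math.} 17 (1972), 273--302.

\bibitem[Dye19]{dyer} M.~Dyer, On the weak order of Coxeter groups, \emph{Canad. J. Math.} 71 (2019), 299--336.

\bibitem[GH25]{gh} K.~Goldman and J.~Huang, A new class of affine $K(\pi,1)$ arrangements, preprint, 2025.

\bibitem[Hae21]{haettel} T.~Haettel, Lattices, injective metrics and the $K(\pi,1)$ conjecture, arXiv preprint, 2021.

\bibitem[HH23]{hh} T.~Haettel and J.~Huang, New Garside structures and applications to Artin groups, arXiv:2305.11622.

\bibitem[MS17]{ms} J.~McCammond and R.~Sulway, Artin groups of Euclidean type, \emph{Invent. Math.} 210 (2017), 231--282.

\bibitem[Ope26]{openai} OpenAI, Harmonic heights and the Artin $K(\pi,1)$ conjecture, preprint, 2026.

\bibitem[PS21]{ps} G.~Paolini and M.~Salvetti, Proof of the $K(\pi,1)$ conjecture for affine Artin groups, \emph{Invent. Math.} 224 (2021), 487--572.

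\bibitem[Par14]{paris} L.~Paris, $K(\pi,1)$ conjecture for Artin groups, \emph{Ann. Fac. Sci. Toulouse Math.} 23 (2014), 361--415.

\bibitem[Sal87]{salvetti} M.~Salvetti, Topology of the complement of real hyperplanes in $\C^N$, \emph{Invent. Math.} 88 (1987), 603--618.

\end{thebibliography}

\end{document}
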